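# Ternary quadratic forms with the same value set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, apart from Kaplansky's two families and up to scaling, only finitely many pairs of inequivalent positive definite ternary quadratic forms represent the same numbers. Among forms that are not multiples of rational forms there are no exceptions. As a consequence, with finitely many exceptions up to scaling, a positive definite ternary form is determined by the set of numbers it represents primitively. The proofs are unconditional and use no computer calculation.

## 1. Introduction

A *positive form* is a positive definite quadratic form with real coefficients. Its value set is $V(f)=f(\mathbb Z^r)$, and equivalence means $\mathrm{GL}_r(\mathbb Z)$-equivalence. Put $h(x,y)=x^2-xy+y^2$. Delone [D] and Watson [Wa] proved:

**(DW)** *Two inequivalent positive binary forms have the same value set if and only if, up to order and equivalence, they are $s\,h(x,y)$ and $s\,h(x,2y)$ for some $s>0$.*

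Indefinite binary forms were treated by Li and by Fouvry and Koymans (see [FK1]). Binary forms of higher degree were treated in the series beginning with [FK2].

In three variables, Schiemann [S] proved that a positive form is determined by its values counted *with multiplicity*. Without multiplicities there are two families of counterexamples. Let
$$F=s\,h(x,y)+t\,\xi^2,\qquad s,t>0,\qquad \xi=z\ \text{ or }\ \xi=x+y+3z.\tag{1}$$
Then $F(x,y,z)$ and $F(x,2y,z)$ have the same value set. Two forms equivalent to these, in either order, are a *Kaplansky pair*.

A pair of positive ternary forms is *standard* if the forms are equivalent or are a Kaplansky pair. It is *sporadic* if it is not standard but the value sets agree. Two pairs are *similar* if they agree up to order, equivalence and a common scalar.

**Previous results.** In 1997 Kaplansky conjectured that sporadic pairs of integral forms consist of regular forms (see [OT], [J]). By Watson's finiteness theorem for regular forms (see [JKS]), this would leave finitely many sporadic pairs up to similarity. The conjecture holds for diagonal forms, by work of Do (see [OT, §1]).

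Jagy and Oishi-Tomiyasu found candidate non-regular sporadic pairs by computer, and Ju [J] proved that four candidates are genuine. Oishi-Tomiyasu [OT] therefore modified the conjecture: every sporadic pair of real forms should come from her list of 53 finite sets of integral forms. She reduced the irrational case to a question about pencils of rational forms and settled it when the pencil has a repeated eigenvalue. For general pencils she proved rational equivalence up to a scalar. To our knowledge, finiteness was open both for integral and for irrational forms.

**New results.**

**Theorem 1.** *Up to similarity there are only finitely many sporadic pairs. More precisely, let $\mu_i(f)$ be the successive minima of $f$, measured by values of $f$. There is an absolute constant $K$ such that, up to similarity, only finitely many non-standard pairs $(f,g)$ have the same values up to $K\min(\mu_3(f),\mu_3(g))$.*

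**Theorem 2.** *Let $f,g$ be positive ternary forms with $V(f)=V(g)$. If $f$ is not a multiple of a rational form, then $(f,g)$ is standard.*

**Corollary 3.** *Up to scaling and equivalence, each of the following statements has only finitely many exceptions.*

1. *A positive ternary form is determined by its value set and its determinant.*
2. *At most two classes of positive ternary forms have a given value set.*
3. *A positive ternary form is determined by its set of values at primitive vectors.*

Hsia [H] conjectured statement 3, without exceptions, for forms in one genus. Jagy has two candidate counterexamples (see [J]). Our statement needs no hypothesis on the genus.

We thus prove the modified Kaplansky conjecture completely for irrational forms, and up to finitely many pairs in general. We do not prove that Oishi-Tomiyasu's list is complete, and we give no numerical value for $K$.

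Theorem 2 is proved in §5. It rules out infinitely many sporadic pairs in a compact set of lattices. The main difficulty in Theorem 1 is that lattices can degenerate, and a value in one layer of $f$ may then occur in a different layer of $g$. We control this in §§6–7.

## 2. Conventions and quoted results

"Reduced" means Minkowski reduced. A reduced form in at most three variables satisfies $f(e_i)=\mu_i$ and $f(v)\asymp\sum\mu_iv_i^2$, and $f(e_2\pm e_1)\le\mu_2+2\mu_1$. The *norm* of a vector is its squared length, and $|x|$ is the largest absolute value of its coordinates. The letter $\ell$ denotes a prime. For sequences we often omit the index $n$, and we pass to subsequences freely.

Besides (DW) we use three results.

**(B)** (Burgess [B].) If $\chi$ is a primitive quadratic character of conductor $d>1$, then for each integer $r\ge1$,
$$\sum_{n\le x}\chi(n)\ll_{r,\varepsilon}x^{1-1/r}d^{(r+1)/(4r^2)+\varepsilon}.$$
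All $r$ are allowed because $d$ is squarefree apart from a bounded power of 2.

**(F)** (Fundamental lemma of the sieve [IK, Ch. 6].) Let $a_n\ge0$ be a finite sequence with $\sum_{d\mid n}a_n=W/d+r_d$. For $s\ge2$, the sum of $a_n$ over $n$ with no prime factor $\le Z$ is
$$(1+O(e^{-s}))\,W\prod_{\ell\le Z}(1-1/\ell)+O\Big(\sum_{d\le Z^s}|r_d|\Big).$$

**(W)** (Weiss [We]; see [TZ, Theorem 1.1], applied to a ray class field.) There is an absolute constant $L$ with the following property. Let $E$ be an imaginary quadratic field of discriminant $-d$, and let $\theta\in\mathcal O_E$ be coprime to the positive integer $m$. Then some $\pi\equiv\theta\pmod m$ generates a prime ideal and has $N(\pi)\ll(dm)^L$.

## 3. Specialisation and rows

Call a sequence $(f_n,g_n)$ of pairs of positive forms *tame* if for each integer vector $v$ there are bounded sequences of integer vectors $w_n,w_n'$ with
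$$f_n(v)=g_n(w_n),\qquad g_n(v)=f_n(w_n')\qquad\text{for all large }n.$$

**Lemma 4.** *A tame sequence has a subsequence lying in a rational subspace $U$ of the space of pairs, such that $V(f)=V(g)$ for every $(f,g)\in U$.*

*Proof.* Let $U$ be minimal among rational subspaces containing infinitely many terms. Given $v$, some fixed $w$ satisfies $f_n(v)=g_n(w)$ for infinitely many terms in $U$. This is a rational linear condition, so by minimality it holds on all of $U$. Now exchange $f$ and $g$. ∎

If only the $w_n$ are assumed to exist, the same proof gives $V(f)\subset V(g)$ on $U$. The forms need not have the same number of variables.

**Lemma 5.** *Let $\varphi\in\mathbb C(t)$ be a quotient of polynomials of degree at most 2, and not a polynomial. Then $\varphi(t)$ is an integer of absolute value at most $M$ for only $O_\varepsilon(M^\varepsilon)$ integers $|t|\le M$, uniformly in $\varphi$.*

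*Proof.* Suppose there are five such points $t_i$. Solving the linear system $P(t_i)=\varphi(t_i)Q(t_i)$ gives $P,Q\in\mathbb Z[t]$ of degree at most 2, with coefficients $M^{O(1)}$ and $Q\ne0$. Comparing degrees shows that $\varphi=P/Q$. After cancelling common factors, the coefficients are still $M^{O(1)}$ and $Q$ is nonconstant. If $\varphi(t)\in\mathbb Z$, then $Q(t)$ divides the nonzero resultant of $P$ and $Q$. Apply the divisor bound. ∎

A *row* is a set $R(\alpha,\beta)=\{(k+\alpha)^2+\beta:k\in\mathbb Z\}$ with $\beta\ge0$.

**Lemma 6.** *Let $\eta>0$, let $X$ be large in terms of $\eta$, and let $\beta\le X^2$. If $R(\alpha,\beta)\cap[0,2X^2]$ is covered by at most $X^{1-\eta}$ rows $R(\alpha',\beta')$, then one of them has $\beta'=\beta$ and $\alpha'\equiv\pm\alpha\pmod1$.*

*Proof.* Assume $|\alpha|,|\alpha'|\le1/2$. At least $X$ integers $k$ must be accounted for. A common value of two rows gives
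$$(k-k'+\alpha-\alpha')(k+k'+\alpha+\alpha')=\beta'-\beta,\qquad k,k'\ll X.$$
If $\beta'\neq\beta$, Lemma 5 allows only $O(X^{\eta/2})$ solutions. So some row with $\beta'=\beta$ has a solution, and then one of the two factors vanishes. ∎

**Lemma 7.** *Let $p_n,p_n'$ be reduced positive binary forms with first minimum 1 and second minima $\asymp a_n$. Let $w_n,w_n'\in\mathbb R^2$ be bounded. Suppose that for each fixed $C$ and all large $n$,*
$$p_n(\mathbb Z^2+w_n)\cap[0,Ca_n]\subset p_n'(\mathbb Z^2+w_n').$$
*Then for each $x\in\mathbb Z^2$ there are bounded $y_n\in\mathbb Z^2$ with $p_n(x+w_n)=p_n'(y_n+w_n')$ for all large $n$.*

*Proof.* This is clear while $a_n$ is bounded, so let $a_n$ be large. Fixing the second coordinate of $x$ and varying the first gives a row with $\alpha\ll1$ and $\beta\ll a_n$. Take $X^2=Ca_n$ with $C$ large. The rows of $p_n'(y+w_n')$ that meet $[0,2X^2]$ have $y_2\ll1$, and hence $\alpha'\ll1$. By Lemma 6, one of them has $\beta'=\beta$ and admits an integer $y_1$ with $y_1+\alpha'=\pm(x_1+\alpha)$. This $y_1$ is bounded. ∎

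**Lemma 8.** *(a) Let $f,g$ be positive binary or ternary forms with first minimum 1 and the same values up to $\min(\mu_2(f),\mu_2(g))+2$. Then $|\mu_2(f)-\mu_2(g)|\le2$.*

*(b) There is an absolute $K_0\ge3$ such that positive binary forms with the same values up to $K_0$ times the smaller second minimum have the same value set.*

*Proof.* (a) Take $f$ reduced and suppose $\mu_2(g)>\mu_2(f)+2$. Then $f(e_2)$ and $f(e_2\pm e_1)$ are squares of integers. By the strict triangle inequality they are all equal. This contradicts $f(e_2+e_1)+f(e_2-e_1)-2f(e_2)=2$.

(b) Otherwise take a counterexample for each $K_0=n$, reduced and scaled to have first minimum 1. By (a) and Lemma 7 the sequence is tame. This contradicts Lemma 4. ∎

## 4. Two lemmas on plane lattices

**Lemma 9.** *Let $q,q'$ be positive binary forms and $\lambda,\lambda'$ real linear forms. Suppose that*
$$\{(q(v),\lambda(v)\bmod1):v\in\mathbb Z^2\}\quad\text{and}\quad\{(q'(v),\lambda'(v)\bmod1):v\in\mathbb Z^2\}$$
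*contain the same elements with first coordinate at most $K_0\min(\mu_2(q),\mu_2(q'))$. Then for all $s,t>0$ the forms*
$$s\,q(v)+t(z+\lambda(v))^2,\qquad s\,q'(v)+t(z+\lambda'(v))^2$$
*are a standard pair.*

*Proof.* Let $\varphi,\psi$ be the reductions of $\lambda,\lambda'$ modulo 1. For $\theta\in\mathbb R/\mathbb Z$ write $[\theta]=\{\pm\theta\}$. By Lemma 8 and (DW) there are two cases.

*Case I: $q$ and $q'$ are inequivalent.* We may assume that $q=h$ and that $q'$ is its restriction to $\mathbb Z\times2\mathbb Z$. Put $e_3=-e_1-e_2$. In the sublattice, only $\pm e_1$ have norm 1, and only $\pm(e_2-e_3)$ have norm 3.

Thus $[\varphi(e_i)]=[\psi(e_1)]$ for $i=1,2,3$. Since the $\varphi(e_i)$ sum to zero, they all equal one element $\theta$ with $3\theta=0$. So $\varphi$ vanishes on vectors of norm 3, and $\psi(e_2-e_3)=0$. Hence $\psi$ is the restriction of $\pm\varphi$. Up to sign, $\varphi$ is $0$ or $(x+y)/3$, and we have a Kaplansky pair.

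*Case II: $q=q'$.* We show that an automorphism of $q$ carries $\varphi$ to $\psi$. Choose a basis $e_1,e_2$ such that $e_1,e_2$ and $e_3=-e_1-e_2$ have norms $a\le b\le c\le a+b$. Permutations of the $e_i$ that preserve norms are automorphisms. If $c=a+b$, we discard $e_3$; in that case independent sign changes of $e_1,e_2$ are automorphisms.

It suffices to arrange $[\varphi(e_i)]=[\psi(e_i)]$ for the retained $e_i$. Indeed, if all three are retained, two of the three signs agree, and any two $e_i$ form a basis. So for each norm $m$ of a retained vector we must show that the multisets
$$\{[\varphi(e_i)]:q(e_i)=m\},\qquad\{[\psi(e_i)]:q(e_i)=m\}$$
are equal.

The vectors of norm $m$ are these $\pm e_i$ and possibly one pair $\pm ke_1$ with $k\ge2$. If that pair occurs, then $a<b$, so $[\varphi(ke_1)]=[\psi(ke_1)]$, and we adjoin this element to both multisets. The resulting multisets have the same underlying set. They are therefore equal, unless they are $\{X,X,Y\}$ and $\{X,Y,Y\}$ with $X\ne Y$. This requires $a=b=c$ or $b=c=k^2a$.

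Suppose $a=b=c$, and write $X=[\theta]$, $Y=[\theta']$. The three values of each character sum to zero. It follows first that $\theta,\theta'\ne0$, and then that $[\theta']=[2\theta]$ and $[\theta]=[2\theta']$. So $3\theta=0$ or $5\theta=0$. The first gives $X=Y$. In the second case, the vectors $e_i-e_j$ of norm $3a$ give $[3\theta]=[3\theta']$, which is again $Y=X$.

Suppose $b=c=k^2a$ with $k\geq 2$. We may assume that $\varphi(e_1)=\psi(e_1)$, and that on $e_2,e_3$ the classes of $\varphi$ are $X,X$ and those of $\psi$ are $X,Y$. Then $\psi(e_1)\neq0$. This forces
$$(\varphi(e_i))_i=(-2\theta,\theta,\theta),\qquad(\psi(e_i))_i=(-2\theta,-\theta,3\theta).$$
The vectors of norm $b+2a$ are $\pm(e_1-e_2)$ and $\pm(e_1-e_3)$. On all of them $\varphi$ has class $[3\theta]=Y$, whereas $[\psi(e_1-e_2)]=X$. This is a contradiction. ∎

**Lemma 10.** *Let $C,C'$ be cosets of lattices $\Lambda,\Lambda'$ in the Euclidean plane, and let $\sigma$ be a reflection in a line through $0$.*

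*(a) Let $G=\{\pm1,\pm\sigma\}$. If $\Lambda=\Lambda'$ and $GC=GC'$, then $C'=\gamma C$ for some $\gamma\in G$.*

*(b) If $\Lambda,\Lambda'$ have the same set of norms and $C\cup\sigma C=C'\cup\sigma C'$, then $C'=C$ or $C'=\sigma C$.*

*Proof.* If a lattice coset is a union of two cosets of proper subgroups, these are the two cosets of one subgroup of index 2. We use this repeatedly.

(a) Suppose the conclusion fails. Then $C$ misses $\pm C'$, so $C\subset\sigma C'\cup-\sigma C'$ and $\sigma C'\subset C\cup-C$. Also $\sigma\Lambda\ne\Lambda$. Hence $\Lambda\cap\sigma\Lambda$ has index 2 in both lattices, and it equals $2\Omega$, where $\Omega=\Lambda+\sigma\Lambda$.

Choose $a\in\Lambda\setminus2\Omega$, put $b=\sigma a$, and take $w\in C\cap\sigma C'$. Then $w+a\in-\sigma C'$ and $w+b\in-C$. Therefore
$$2w\in(a+\sigma\Lambda)\cap(b+\Lambda)=a+b+2\Omega.$$
So $C$ and $\sigma C'$ lie in $W=(a+b)/2+\Omega$. This set is $G$-stable and consists of two $\Lambda$-cosets. Since $2w\notin\Lambda$, they are $C$ and $-C$. But $C'\subset W$, a contradiction.

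(b) Suppose the conclusion fails. First assume that one coset is contained in the other or in its mirror image, say $C'\subsetneq C$. By (DW), $\Lambda$ is hexagonal and $\Lambda'$ has index 2. Thus $C=C'\sqcup\sigma C'$, and $\sigma$ acts on $C$ without fixed points. But a reflection of the hexagonal lattice swaps the vectors $a,b$ of some basis. For $w\in C$ we have $\sigma w-w=k(a-b)$ with $k\in\mathbb Z$, and then $w+ka$ is fixed. This is a contradiction.

Otherwise $\Lambda_0=\Lambda\cap\Lambda'=\Lambda\cap\sigma\Lambda'=\Lambda'\cap\sigma\Lambda$ has index 2 in $\Lambda$ and $\Lambda'$, and it is $\sigma$-stable. By (DW), $\Lambda$ and $\Lambda'$ are isometric. Modulo $\Lambda_0$ write
$$\Lambda=\{0,a\},\quad\Lambda'=\{0,b\},\quad C=\{w,w+a\},\quad C'=\{w,w+b\}.$$
Then $\sigma$ swaps $w+a=C\cap\sigma C'$ and $w+b=C'\cap\sigma C$, and it does not fix $w$. So it fixes $a+b$ and cannot swap $a$ and $b$. Hence it acts trivially on $\frac12\Lambda_0/\Lambda_0$, and $\sigma w-w\equiv a+b$.

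It follows that $\Lambda_0=\langle2\alpha,2\beta\rangle$ with $\sigma\alpha=\alpha$, $\sigma\beta=-\beta$ and $a+b\equiv\beta$. Our two lattices are thus $\langle\alpha,2\beta\rangle$ and $\langle\alpha+\beta,2\beta\rangle$. They agree on the line $\mathbb R\beta$. Off this line the first contains $\alpha$, while all vectors of the second are longer than $\alpha$. So they have different numbers of vectors no longer than $\alpha$, a contradiction. ∎

## 5. Proof of Theorem 2

As in [OT] we pass to pencils. As in [FK2] we then turn equality of value sets into a covering by sublattices.

Let $\omega_1,\dots,\omega_k$ be a basis of the $\mathbb Q$-span of $V(f)$, so that $k\ge2$. Write $f=\sum\omega_iA_i$ and $g=\sum\omega_iA_i'$ with rational quadratic forms $A_i,A_i'$. The $A_i$ are linearly independent, and so are the $A_i'$.

For $B$ in the rational span $\mathcal P$ of the $A_i$, let $B'$ be the same combination of the $A_i'$. Then
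$$(A,B)(\mathbb Z^3)=(A',B')(\mathbb Z^3)\qquad(A,B\in\mathcal P).\tag2$$
Approximating the $\omega_i$ by rationals, fix $A\in\mathcal P$ with $A$ and $A'$ positive. Eigenvalues of $B$ are taken relative to $A$, and those of $B'$ relative to $A'$. By (2), $B$ and $B'$ have the same least and the same greatest eigenvalue.

### 5.1. Every $B\in\mathcal P$ has a repeated eigenvalue

This case is due to Oishi-Tomiyasu; we deduce it from Lemma 9. A repeated eigenvalue is rational. So each $B\notin\mathbb QA$ is, modulo $\mathbb QA$, a multiple of the square of a rational linear form. If $\xi_1,\xi_2$ are independent, then $\xi_1^2-\xi_2^2$ has three distinct eigenvalues. Hence $\mathcal P$ is spanned by $A$ and one square $B=\xi^2$.

All values of $B'$ are rational squares. Diagonalising shows that $B'=\xi'^2$, since otherwise $B'$ would represent 2 over $\mathbb Q$. Let $\nu$ be the common nonzero eigenvalue. Then $q=A-\xi^2/\nu$ and $q'=A'-\xi'^2/\nu$ are semidefinite of rank 2.

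In suitable integral coordinates $q,q'$ depend only on $v\in\mathbb Z^2$, while $\xi=r(z+\lambda(v))$ and $\xi'=r'(z+\lambda'(v))$. Apply (2) to $(q,\xi^2)$. The points with $q=0$ give $r^2=r'^2$. Lemma 9 now shows that $(f,g)$ is standard.

### 5.2. Some $B\in\mathcal P$ has eigenvalues $\lambda_1<\lambda_2<\lambda_3$

**Claim.** *Let $(A',B')$ be any pair of rational ternary quadratic forms, with $A'$ positive, having these same eigenvalues. There are at most eight rational linear maps $\kappa$ such that all but $O(T^{2+\varepsilon})$ integer solutions of*
$$A(x)=A'(y)\le T^2,\qquad B(x)=B'(y)$$
*satisfy $y=\kappa x$ for one of them.* Constants here may depend on the forms.

*Proof.* Let $\chi$ be the characteristic polynomial, and put $E=\mathbb Q[\lambda]/(\chi)$, a product of number fields. The operators $A^{-1}B$ and $A'^{-1}B'$ identify the two spaces with $E$, in such a way that
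$$A(x)=\mathrm{Tr}(\beta x^2),\quad B(x)=\mathrm{Tr}(\lambda\beta x^2),\quad A'(y)=\mathrm{Tr}(\beta'y^2),\quad B'(y)=\mathrm{Tr}(\lambda\beta'y^2)$$
with $\beta,\beta'\in E^\times$. The orthogonal complement of $\{1,\lambda\}$ for the trace form is spanned by the invertible element $\theta=1/\chi'(\lambda)$. So the equations become
$$\beta x^2-\beta'y^2=t\theta,$$
where $t\ll T^2$ is rational with bounded denominator.

For $t\ne0$, in each field factor of $E$ this reads $(x+y\sqrt r)(x-y\sqrt r)=t\theta/\beta\neq0$, with $r=\beta'/\beta$. The ideal generated by the first factor has $O(T^\varepsilon)$ possibilities. Each has $(\log T)^{O(1)}$ generators whose conjugates are all $O(T)$. So the nonzero $t$ contribute $O(T^{2+\varepsilon})$ solutions.

For $t=0$, the $x\notin E^\times$ contribute $O(T^2)$ solutions. All other solutions have $y=\kappa x$ with $\kappa\in E$ and $\kappa^2=\beta/\beta'$. ∎

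We next check that $\lambda_2$ is an eigenvalue of our $B'$. The number of $x\in\mathbb Z^3$ with
$$A(x)\le T^2,\qquad|B(x)-\lambda_2A(x)|\le\delta A(x)$$
is asymptotic to $v(\delta)T^3$. Here $v(\delta)\gg\delta\log(1/\delta)$ for small $\delta$, because $B$ has a saddle point of value $\lambda_2$ on the sphere $A=1$. By the Claim, applied to $(A,B)$ and itself, these $x$ give at least $(v(\delta)/8-o(1))T^3$ distinct values of $(A,B)$.

If $\lambda_2$ were not an eigenvalue of $B'$, it would be a regular value of $B'$ on the sphere $A'=1$. The corresponding volume would then be $O(\delta)$, contradicting (2) for small $\delta$. So the Claim applies to our $(A',B')$.

For each $x\in\mathbb Z^3$ choose $y\in\mathbb Z^3$ with $g(y)=f(x)$. Outside a set of density zero, $y=\kappa x$ for one of the maps in the Claim. A map with $g\circ\kappa\ne f$ accounts only for the $x$ on a quadric. Hence almost every $x$ satisfies $\kappa x\in\mathbb Z^3$ for one of finitely many rational isometries $\kappa$ from $f$ to $g$. This condition is periodic in $x$, so every $x$ satisfies it. The same holds with $f$ and $g$ exchanged.

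We may therefore view $f$ and $g$ as the restrictions of $f$ to lattices $L,L'\subset\mathbb Q^3$ with
$$\Gamma L=\Gamma L',$$
where $\Gamma$ is the group of rational isometries of $f$ and $\Gamma L=\bigcup_\gamma\gamma L$. The group $\Gamma$ preserves $A$ and $B$, so it consists of sign changes in an eigenbasis. It contains $-1$.

Suppose $|\Gamma|\le4$. A group is not a union of two proper subgroups, so each lattice lies in a $\Gamma$-image of the other. Comparing covolumes gives $L'=\gamma L$.

Suppose $|\Gamma|=8$. Then the eigenlines are rational. Use eigencoordinates $(x_1,x_2,z)$, scaled so that $z(L)=z(L')=\mathbb Z$, and let $\sigma(x_1,x_2)=(x_1,-x_2)$. The preceding argument, applied in the plane $z=0$, lets us assume that $L$ and $L'$ meet this plane in the same lattice. Their sections at $z=1$ then satisfy the hypothesis of Lemma 10(a). These sections generate the lattices, so again $L'=\gamma L$.

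In both cases $f$ and $g$ are equivalent. This proves Theorem 2. ∎

**Corollary 11.** *A sequence of pairwise non-similar, non-standard pairs of positive ternary forms is never tame.*

*Proof.* Suppose it is tame, and take $U$ from Lemma 4. Then $\dim U\ge2$. Choose a pair of positive forms $(f,g)\in U$ lying in no proper rational subspace of $U$. If $f$ were a multiple of a rational form, then $V(f)=V(g)$ would put $(f,g)$ on a rational line. So $(f,g)$ is standard by Theorem 2.

The standard pairs are the positive pairs in a countable union of rational subspaces. One of these subspaces contains $(f,g)$, and hence contains $U$. So infinitely many terms are standard, a contradiction. ∎

## 6. Two uniform estimates

Let $p$ be a positive binary form with $p(1,0)=1$, and let $u,u'\in\mathbb R^2$. Define the *height* $H(p,u,u')$ as the least positive integer $t$ for which all nonconstant coefficients of the polynomials $t\,p(x+u)$ and $t\,p(x+u')$ are integers. The height is $\infty$ if there is no such $t$.

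**Proposition 12.** *Let $M\ge2$, $\delta\in\mathbb R$ and $H(p,u,u')>M^3$. There is a set $\mathcal R$ of linear isometries of $(\mathbb R^2,p)$ such that all but $O(M^{1.9})$ solutions of*
$$p(x+u)-p(y+u')=\delta,\qquad x,y\in\mathbb Z^2,\quad|x|,|y|\le M,$$
*satisfy $y+u'=\rho(x+u)$ for some $\rho\in\mathcal R$. The implied constant is absolute.*

*If $\delta\ne0$, then $\mathcal R$ is empty. If $\mathcal R$ is nonempty, then for some reflection $\sigma$ either $\mathcal R=\{\rho_0,\rho_0\sigma\}$, or $p$ is not integral and $\mathcal R=\{\pm1,\pm\sigma\}$.*

*Proof.* **Slicing.** Put $\Phi=p(x+u)-p(y+u')-\delta$. By Minkowski's linear forms theorem there is an integer $1\le t\le M^3$ with the following properties. The coefficients of $x_1x_2$ and $x_2^2$ in $tp$ are within $M^{-7/6}$ of integers. The four linear coefficients of $t\Phi$ are within $M^{-1/6}$ of integers.

The errors form a polynomial
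$$\Psi=e(x)-e(y)+\text{linear terms},$$
where $e$ is a quadratic form with no $x_1^2$ term, and $e=0$ if $p$ is integral. By the height assumption, $\Psi\ne0$.

At our solutions, $\Psi\ll M^{5/6}$ and $\Psi$ is constant modulo 1. So the solutions lie on $O(M^{5/6})$ varieties
$$S_k=\{\Phi=0,\ \Psi=k\}\subset\mathbb C^4.$$
Since $\Phi$ is irreducible and does not divide $\Psi-k$, each nonempty $S_k$ has pure dimension 2 and degree at most 4.

**Components that are not planes.** We show that such a component $S$ contains $O_\varepsilon(M^{1+\varepsilon})$ of our points. Put $r=x-y$, $s=x+y$, $a=u-u'$ and $b=u+u'$. With $\langle x,x\rangle=p(x)$,
$$\Phi=\langle r+a,s+b\rangle-\delta.$$
Both $\Phi$ and $\Psi$ are affine in each of $r$ and $s$ separately. So the fibres of $S_k$ over $r$, and over $s$, are affine subspaces. As $\dim S_k=2$, a generic fibre has at most one point.

If neither projection of $S$ were dominant, $S$ would be a product of two curves. The equation $\Phi=0$ would force both to be lines. So we may assume that the projection to $r$ is dominant. By Cramer's rule, $S$ is then given by $s=s(r)$, where each coordinate of $s(r)$ is a quotient of polynomials of degree at most 2. This holds off a curve of bounded degree, which contains $O(M)$ of our points.

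Suppose that $s(r)$ is polynomial. The identity $\Phi=0$ gives $\delta=0$ and $s(r)+b=\kappa(r)J(r+a)$, where $J$ is rotation through a right angle and $\kappa$ is a polynomial. Since $S$ is not a plane, $\kappa$ is nonconstant. For generic $v$, the equation $\tau\kappa(\tau v-a)=1$ then has at least two roots $\tau$. These give two points of $S$ with $s+b=Jv$, which is impossible.

So some coordinate of $s(r)$ is $P/Q$ in lowest terms with $Q$ nonconstant. The top-degree part of $Q$ is nonzero on one of the vectors $(1,0),(0,1),(1,1)$. Cover the integer points $|r|\le2M$ by $O(M)$ lines in that direction. At most four lines contain a common zero of $P$ and $Q$, and these contribute $O(M)$ points. On every other line $P/Q$ is not a polynomial, and Lemma 5 gives $O(M^\varepsilon)$ points.

Summing over $k$, these components contribute $O(M^{11/6+\varepsilon})$ points.

**Planes.** A plane not defined over $\mathbb R$ contains $O(M)$ of our points, so such components contribute $O(M^{11/6})$ in total.

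The direction of a real plane in $\{\Phi=0\}$ is totally isotropic for $p(x)-p(y)$, so it is the graph of an isometry $\rho$. Put $X=x+u$ and $Y=y+u'$. The plane is $Y=\rho X+w$, and $\Phi=0$ forces $w=0$ and $\delta=0$. Thus all real planes pass through $X=Y=0$, and they occur for only one $k$.

Write $\Psi=e(X)-e(Y)+\lambda(X)-\lambda'(Y)+k_0$ with $\lambda,\lambda'$ linear. Then $\rho$ must satisfy $e\circ\rho=e$ and $\lambda'\circ\rho=\lambda$. If $e\ne0$, it is not proportional to $p$, and the first condition confines $\rho$ to a group $\{\pm1,\pm\sigma\}$. If $e=0$, then $(\lambda,\lambda')\ne(0,0)$, and the second condition leaves either nothing or a set $\{\rho_0,\rho_0\sigma\}$. ∎

The next lemma combines Burgess's bound with Vinogradov's trick and a sieve, in the manner of Pollack [P].

**Lemma 13.** *There is an absolute $\kappa>0$ such that, for all large $Y$ and every imaginary quadratic field of absolute discriminant at most $Y^{6.4}$,*
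$$\sum_{Y^\kappa<\ell\le Y,\ \ell\text{ inert}}\frac1\ell\ \ge\ \frac1{100}.$$

*Proof.* Let $\chi$ be the character of the field and put $X=Y^{1.61}$. Since $1.61>6.4/4$, (B) gives an absolute $\delta>0$ with $\sum_{n\le x}\chi(n)\ll X^{1-\delta}$ for all $x\le X$.

Fix a small $\varepsilon<\delta/2$. Put $Z=X^{\varepsilon^2}$ and $\Pi=\prod_{\ell\le Z}(1-1/\ell)$. Call an integer *rough* if it has no prime factor $\le Z$. By (F) with $s=1/\varepsilon$,
$$\sum_{n\le X\text{ rough}}\frac{1-\chi(n)}2=\big(\tfrac12+O(\varepsilon)\big)X\Pi.$$
Every $n$ that contributes has a prime factor $\ell>Z$ with $\chi(\ell)\ne1$.

For $Z<\ell\le X^{1-2\varepsilon}$, (F) shows that $(1+O(\varepsilon))X\Pi/\ell$ rough integers $n\le X$ are divisible by $\ell$. The number of rough $n\le X$ with a prime factor above $X^{1-2\varepsilon}$ is
$$\ll\frac X{\log X}\sum_{m\le X^{2\varepsilon}\text{ rough}}\frac1m\ll\varepsilon X\Pi.$$
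Hence the sum of $1/\ell$ over $Z<\ell\le X$ with $\chi(\ell)\ne1$ is at least $\frac12-O(\varepsilon)$. Ramified primes contribute $o(1)$. Primes in $(Y,X]$ contribute at most $\log1.61+o(1)<0.48$. Take $\varepsilon$ small enough. ∎

## 7. Proof of Theorem 1

Suppose the theorem is false. Then there are pairwise non-similar, non-standard pairs $(f_n,g_n)$ with the same values up to $n\mu$, where $\mu=\min(\mu_3(f_n),\mu_3(g_n))$. By Corollary 11, no subsequence is tame, for any choice of bases.

Take the forms reduced, with common first minimum 1. By Lemma 8(a), $a:=\mu_2(f)\asymp\mu_2(g)$. After passing to a subsequence we are in one of the cases 7.1, 7.2 or 7.3.

### 7.1. The case $\mu\ll1$

If both third minima are bounded, the sequence is tame. So suppose that $\mu_3(f)\ll1$ and $\mu_3(g)\to\infty$. For fixed $v$ and large $n$, the number $f(v)$ is then a value of the binary form $p'=g(\cdot,\cdot,0)$ at a bounded vector.

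Apply the one-sided version of Lemma 4 and choose a positive rational point of $U$. After scaling, we obtain an integral positive ternary form $f_0$ and an integral positive binary form $p_0$ with $V(f_0)\subset V(p_0)$.

Take a large prime $\ell$ modulo which $p_0$ is anisotropic. Then $f_0$ has a nonsingular zero modulo $\ell$, so it takes a value divisible by $\ell$ exactly once. The form $p_0$ takes no such value. This is a contradiction.

### 7.2. The case $\mu\to\infty$ and $a\ge\mu^\eta$, for a fixed $0<\eta<1$

Complete the square in the first variable:
$$f=(z+\lambda(v))^2+q(v),\qquad g=(z+\lambda'(v))^2+q'(v).$$
Here $q(v)\asymp av_1^2+\mu_3(f)v_2^2$, and similarly for $q'$. The set $V(f)$ is the union of the rows $R(\lambda(v),q(v))$, and similarly for $g$.

Put $X^2=C\mu$ with $C$ a large constant. Each form has $O(X/\sqrt a)=O(X^{1-\eta})$ rows meeting $[0,2X^2]$. By Lemma 6, the two sets in Lemma 9 agree up to $X^2$. So $(f,g)$ is standard, a contradiction.

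### 7.3. The case $\mu\to\infty$ and $a=\mu^{o(1)}$

Complete the square in the first two variables:
$$f=p(x+zu)+cz^2,\qquad g=p'(y+zu')+c'z^2.$$
Assume $c\le c'$, so that $c\asymp\mu$ and $a=c^{o(1)}$. The forms $p,p'$ have the same values below $c$. By Lemma 8(b) they have the same value set.

By (DW) we may place both in one plane. Changing notation, there are a reduced form $p$ with $p(1,0)=1$, lattices $\Lambda,\Lambda'\subset\mathbb Z^2$, and bounded vectors $u,u'$, such that the values of $f$ and $g$ in *layer* $z$ are
$$cz^2+p(\Lambda+zu)\qquad\text{and}\qquad c'z^2+p(\Lambda'+zu').$$
Either $\Lambda=\Lambda'=\mathbb Z^2$, or $p=h$ and $\{\Lambda,\Lambda'\}=\{\mathbb Z^2,\mathbb Z\times2\mathbb Z\}$. We may take $\Lambda,\Lambda'$ independent of $n$. Note that $p(\Lambda)=p(\Lambda')=p(\mathbb Z^2)$, and that layers $z$ and $-z$ have the same values.

Put $H=H(p,u,u')$. Along a subsequence, either $H\ge c^\eta$ for a fixed $\eta>0$, or $H=c^{o(1)}$.

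#### Large height: $H\ge c^\eta$

Put
$$M=\min(\tfrac12H^{1/3},\,2\sqrt c),\qquad M_0=M^{0.99},\qquad\mathcal B=\{x\in\mathbb Z^2:|x|\le M_0\}.$$
Then $c\le M^{O(1)}$ and $a=M^{o(1)}$. On $\mathcal B$ we have $p(x+u)=o(M^2)$, and hence $p(x+u)=o(c)$.

**Step 1.** *Each fixed class $x_0+m\mathbb Z^2$ contains $\gg_m|\mathcal B|$ points $x\in\mathcal B$ with $c+p(x+u)\notin p(\mathbb Z^2)$. The same holds with $u'$ in place of $u$.*

Let $H_0=H(p,u,0)\le H$. If $H_0>8M^3$, then $M=2\sqrt c$. Any solution of $c+p(x+u)=p(y)$ with $x\in\mathcal B$ has $\frac34|y|^2\le2c$, so $|y|\le M$. By Proposition 12 with $\delta=-c$, there are only $O(M^{1.9})=o(|\mathcal B|)$ solutions.

Now let $H_0\le8M^3$. The form $H_0p$ is integral, of discriminant $-D$ with $D\le M^{6+o(1)}$. Put
$$P(x)=H_0\,(c+p(x+u)).$$
Its nonconstant coefficients are integers. If $P(0)\notin\mathbb Z$, then no $P(x)$ is a value of $H_0p$, and we are done. So assume $P\in\mathbb Z[x]$. Then $Du\in\mathbb Z^2$ and $D^2H_0c\in\mathbb Z$.

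Apply Lemma 13 to $\mathbb Q(\sqrt{-D})$ with $Y=M^{0.95}$. This is allowed because $0.95\cdot6.4>6$. From the inert primes in $(Y^\kappa,Y]$, discard the $O(1)$ that divide the positive integer $2mD^3H_0c$.

For each remaining $\ell$, the polynomial $P$ has $\ell+1$ zeros modulo $\ell$, all nonsingular. So $(1+o(1))|\mathcal B|/(m^2\ell)$ points of our class in $\mathcal B$ satisfy $\ell\mid P(x)$. At each zero, one partial derivative is a unit modulo $\ell$. Fixing the other coordinate and using Hensel's lemma, we find that only
$$O\big(M_0(1+M_0/\ell^2)\big)=o(|\mathcal B|/\ell)$$
points satisfy $\ell^2\mid P(x)$.

If $\ell$ divides $P(x)$ exactly once, then $P(x)$ is not a value of $H_0p$. Each $P(x)$ is a positive integer of size $M^{O(1)}$, so it has $O(1)$ prime factors above $Y^\kappa$. Summing over $\ell$ proves Step 1.

**Step 2.** Let $x\in\Lambda\cap\mathcal B$ be a point supplied by Step 1. The value $c+p(x+u)<2c$ must occur in layer 1 of $g$. So
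$$p(x+u)-p(y+u')=c'-c\qquad\text{for some }y\in\Lambda'.\tag3$$
Here $|y|\le M$, because $c'\ge c$.

Apply Proposition 12 to (3). For $\rho\in\mathcal R$ put
$$X_\rho=\{x\in\mathbb Z^2:\rho(x+u)\in\Lambda'+u'\}.$$
The union of these sets contains $\gg|\mathcal B|$ points of $\mathcal B$ in each fixed class $x_0+m\mathbb Z^2\subset\Lambda$. In particular $\mathcal R\ne\emptyset$, so $c=c'$.

Each $X_\rho$ is empty or a coset of a subgroup of $\mathbb Z^2$. A coset of index $I\le\infty$ has $O(M_0^2/I+M_0)$ points in $\mathcal B$. So along a subsequence, each of the at most four sets $X_\rho$ either is a fixed coset of finite index or has $o(|\mathcal B|)$ points in $\mathcal B$. The sets of the first kind must cover $\Lambda$, since otherwise they would miss a whole residue class. Thus
$$\Lambda+u\subset\bigcup_{\rho\in\mathcal R}\rho^{-1}(\Lambda'+u').$$
As $c=c'$, we may exchange $f$ and $g$, keeping the same equation (3) and the same $\mathcal R$. This gives
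$$\Lambda'+u'\subset\bigcup_{\rho\in\mathcal R}\rho(\Lambda+u).$$

If $\mathcal R=\{\rho_0,\rho_0\sigma\}$, apply Lemma 10(b) to $\Lambda+u$ and $\rho_0^{-1}(\Lambda'+u')$. Otherwise $p$ is not integral, so $\Lambda=\Lambda'$, and Lemma 10(a) applies. In both cases a linear isometry carries $\Lambda+u$ onto $\Lambda'+u'$. Since $c=c'$, the forms $f$ and $g$ are equivalent, a contradiction.

#### Small height: $H=c^{o(1)}$

We show that the sequence is tame. The integral form $Hp$ has discriminant $-D$ with $D=c^{o(1)}$, and $Du,Du'\in\mathbb Z^2$. Write $p(x)=N(x_1+x_2\tau)$ with $\tau\in E=\mathbb Q(\sqrt{-D})$, where $N$ is the field norm.

Identify $\mathbb Q^2$ with $E$ by $x\mapsto HD(x_1+x_2\tau)$. Then $\mathbb Z^2$, $u$ and $u'$ lie in $\mathcal O_E$, and $N=(HD)^2p$. The index $m$ of $2\mathbb Z^2$ in $\mathcal O_E$ is $c^{o(1)}$, and $m\mathcal O_E\subset\Lambda\cap\Lambda'$.

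**Step 1.** *Fix an integer $z\ge1$ and a constant $C$, and let $n$ be large. For every nonzero $\alpha\in\Lambda+zu$ with $p(\alpha)\le Ca$, there is an integer $j\ge0$ with $cz^2=c'j^2$ and $p(\alpha)\in p(\Lambda'+ju')$.*

Put $\delta_j=(HD)^2(cz^2-c'j^2)$. Let $J$ be the set of $j\ge0$ for which $c'j^2<c(z^2+1)$ and $\delta_j$ is a nonzero integer. Then $|J|\le z+1$, and $|\delta_j|\le c^{O(1)}$ for $j\in J$.

Fix $\varepsilon>0$ small in terms of $z$. Lemma 13 gives at least $c^{\kappa\varepsilon}/100$ inert primes up to $c^\varepsilon$. So we can choose distinct inert primes $\ell_j\le c^\varepsilon$, for $j\in J$, with $\ell_j\nmid2m\delta_jN(\alpha)$.

The norm is surjective on units modulo $\ell_j^2$. By the Chinese remainder theorem and (W), there is a prime element $\pi\in\mathcal O_E$ with $N(\pi)\le\sqrt c$ and
$$\pi\equiv1\pmod m,\qquad N(\alpha\pi)+\delta_j\equiv\ell_j\pmod{\ell_j^2}\quad(j\in J).$$
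Then $\alpha\pi\in\Lambda+zu$ and $p(\alpha\pi)<c$. So $cz^2+p(\alpha\pi)$ is a value of $g$. This means that
$$N(\alpha\pi)+\delta_j=N(\beta),\qquad\beta\in\Lambda'+ju',$$
for some $j\ge0$ with $c'j^2<c(z^2+1)$. Thus $\delta_j$ is an integer. A norm has even valuation at every inert prime, so $j\notin J$. Hence $\delta_j=0$.

Now $N(\beta)=N(\alpha)\pi\bar\pi$. So $\beta=\beta_0\pi$ or $\beta=\beta_0\bar\pi$, with $\beta_0\in\mathcal O_E$ and $N(\beta_0)=N(\alpha)$. Since $\pi\equiv\bar\pi\equiv1\pmod m$, we have $\beta_0\in\Lambda'+ju'$. This proves Step 1.

Taking $z=1$ gives $c=c'$, so that always $j=z$. The situation is now symmetric in $f$ and $g$. Therefore, for fixed $z$ and $C$ and large $n$, the cosets $\Lambda+zu$ and $\Lambda'+zu'$ have the same *nonzero* values of $p$ up to $Ca$.

**Step 2.** *They also agree on the value $0$.*

By symmetry, suppose that $zu\in\Lambda$ and $zu'\notin\Lambda'$. Then the minimum of $p$ on $\Lambda'+zu'$ is 1, attained at some $w$. Take $e\in\Lambda'$ with $p(e)=1$. Since $p(w+e)+p(w-e)=4$, one of these two values lies in $[2,3]$. It belongs to $p(\Lambda)=p(\Lambda')$, so the second minimum of $\Lambda'$ is at most 3.

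The lines of $\Lambda'$ parallel to $e$ are therefore at distance $d\le\sqrt3$ apart, and
$$1=\mathrm{dist}(w,\Lambda')^2\le(1+d^2)/4.$$
So equality holds: $\Lambda'$ is the lattice of $x^2+3y^2$, and $w$ is the centre of one of its rectangles. All values on $\Lambda'+w$ are then odd. This is impossible, because $4\in p(\Lambda)$.

Finally, use reduced bases of $\Lambda$ and $\Lambda'$, completed by $(u,1)$ and $(u',1)$. Lemma 7, applied to each layer in both directions, shows that the sequence is tame. This last contradiction proves Theorem 1. ∎

## 8. Proof of Corollary 3

The determinants in a Kaplansky pair have ratio 4. With Theorem 1 this gives statement 1. It also shows that three forms cannot be pairwise Kaplansky pairs, which gives statement 2.

The primitive values determine the value set. So for statement 3 it remains to consider (1) with $s=1$. We must show that $F(x,y,z)$ and $F(x,2y,z)$ have the same primitive values for only finitely many $t$.

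Suppose they do. If $w$ is primitive with odd second coordinate, then $2w$ is primitive in $\mathbb Z\times2\mathbb Z\times\mathbb Z$. So there is a primitive $w'\in\mathbb Z^3$ with $F(w')=4F(w)$, that is,
$$4h(w)-h(w')=t\,\big(\xi(w')^2-4\xi(w)^2\big).\tag4$$
Both sides are nonzero. Otherwise $h(w')$ and $\xi(w')$ would be even, which forces $w'\in2\mathbb Z^3$.

Taking $w=(2,1,z)$ with $\xi(w)=0$ gives $t\le12$. For any $t_0>0$, taking $w=(0,1,0)$ bounds $w'$ when $t_0\le t\le12$. So (4) allows only finitely many $t$ in that range.

For small $t$, take $w=(0,1,k)$ with $0\le k\le t^{-1/2}$. Then $h(w')\ll1$. For each value of $h(w')$, equation (4) factors a nonzero integer of size $O(1/t)$ as
$$(\xi(w')-2\xi(w))(\xi(w')+2\xi(w)).$$
By the divisor bound this accounts for only $O(t^{-1/4})$ values of $k$. So $t$ is bounded away from zero, and the proof is complete. ∎
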